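# Saddle Point Problems in Almost Linear Memory and Polynomially Many Queries: Implementing the Proximal Point Step

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the memory needed to solve ill-conditioned convex-concave saddle point problems in $d$ variables. Extra-gradient and optimistic gradient methods store a few vectors, but their cost grows linearly with the condition number. Cutting-plane methods depend only logarithmically on it, but store about $d^2$ numbers. We show that the two advantages can be combined when the objective has a Lipschitz Hessian. For every fixed $\gamma>0$, a proximal point step of any length can be computed with $O(d^{1+\gamma}\ell^3)$ bits and $\mathrm{poly}(d,\ell)$ function evaluations. Here $\ell$ is the *logarithm* of the problem parameters, including the stepsize and the Lipschitz constant of the Hessian. The same bounds follow for strongly convex-strongly concave problems, constrained convex-concave problems and convex minimization. The memory exponent is optimal up to $\gamma$.

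## 1 Introduction

This paper concerns the saddle point problem
$$\min_{x\in\mathbb R^{d_x}}\ \max_{y\in\mathbb R^{d_y}}\ f(x,y),\qquad d=d_x+d_y,\tag{1}$$
where $f$ is convex in $x$, concave in $y$, and available through an oracle. Zero-sum games and Lagrangian formulations of convex programs have this form. Convex minimization is the case $d_y=0$.

The Proximal Point (PP) method (Rockafellar, 1976) is an ideal algorithm for (1): with a large enough stepsize, one step solves the problem. Mokhtari, Ozdaglar and Pattathil (2019) showed that Extra-gradient (EG) and Optimistic Gradient Descent Ascent (OGDA) approximate PP when the stepsize is of order $1/L$, where $L$ is the smoothness constant. This restriction leads to $O(\kappa\log(1/\epsilon))$ iterations for condition number $\kappa$. That rate is optimal when $d$ is large compared with $\kappa$ (Zhang et al., 2019).

When $\kappa$ is much larger than $d$, cutting-plane methods need only $\mathrm{poly}(d,\log(\kappa/\epsilon))$ queries. The advantage that EG and OGDA keep is their linear memory. Woodworth and Srebro (2019, Question 2) asked whether polynomially many queries and nearly linear memory can be had together, already for convex minimization.

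We show that they can, up to a factor $d^\gamma$ in memory, for objectives with a Lipschitz Hessian. The Lipschitz constant enters only through its logarithm. It may therefore be superpolynomially large, and the Hessian at one point need not describe the function at any useful distance. For example, the class contains fine smoothings of polyhedral functions with exponentially many pieces.

Our algorithm uses a dense $d\times d$ preconditioner without storing it. It stores a few vectors and recomputes any entry from the oracle when needed. The main step (Proposition 1) shows that about $d^{\gamma/2}$ stored vectors generate points whose Hessians capture the global geometry of a convex function on a prescribed subspace, whatever its dimension. Finding these vectors requires one convex minimization in that subspace. This gives a recursion on the dimension whose depth depends only on $\gamma$.

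The result does not settle the question of Woodworth and Srebro as posed. They consider nonsmooth functions, deterministic algorithms and a polylogarithmic memory overhead. Our polynomial also has a very large degree, so the method is not intended for practice.

| Method | Memory (bits) | Queries |
|---|---|---|
| EG and OGDA (Mokhtari et al., 2019) | $\tilde O(d)$ | $O(\kappa\log(1/\epsilon))$ |
| Cutting planes (Nemirovski and Yudin, 1983) | $\tilde O(d^2)$ | $\mathrm{poly}(d,\ell)$ |
| Recursive cutting planes (Blanchard et al., 2023b) | $\tilde O(d^2/p)$ | $(O(d\ell/p))^p$ |
| **This paper**$^\star$ | $\tilde O(d^{1+\gamma})$ | $\mathrm{poly}(d,\ell)$ |

*Table 1: Strongly convex-strongly concave problems. ($^\star$Randomized, for any fixed $\gamma>0$, and the only row that assumes a Lipschitz Hessian.)*

**Related Work.** Marsden et al. (2022) proved that optimal query complexity in nonsmooth convex minimization requires superlinear memory. Stronger tradeoffs are due to Blanchard et al. (2023a), Chen and Peng (2023) and Menart et al. (2026). For feasibility problems with only a separation oracle, Blanchard (2024) showed that deterministic algorithms with subquadratic memory need polynomially many queries in $1/\epsilon$; see also Yu and Blanchard (2026). The closest published upper bound is that of Blanchard et al. (2023b) in Table 1. Its query bound is exponential in a power of $d$ once the memory exponent is below 2.

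Linear systems can be solved in polynomial time and nearly linear space (Liu et al., 2025). This covers quadratic objectives and single Newton steps. However, the global iteration bounds of Newton-type methods are polynomial in the Lipschitz constant of the Hessian (Monteiro and Svaiter, 2012). Kelner et al. (2022) study low-memory methods for objectives that split into a few orthogonal scales.

Several of our ingredients are known. Centering by random sampling follows Bertsimas and Vempala (2004). Blanchard (2024) remarked, as an obstacle to lower bounds, that a point where many affine pieces tie allows them to be read again. Raising a Gram matrix to an entrywise power is a standard device (Alon, 2003). So are the change of variables by a gradient map and the divergence form of the Hessian determinant.

**Outline.** Section 2 gives the model and assumptions. Section 3 states the results for the PP step (Theorem 1) and for problem (1) (Theorems 2 and 3). Section 4 presents the geometric result (Proposition 1). Section 5 builds the preconditioner (Proposition 2) and the minimization algorithm (Theorem 4). Section 6 concludes. Proofs are in the supplementary material.

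**Notation.** We write $z=(x,y)$. The Euclidean and operator norms are $\|\cdot\|$, and $\|\cdot\|_F$ is the Frobenius norm. The gauge of a convex body $K$ with the origin in its interior is $\|u\|_K=\inf\{t>0:u\in tK\}$. Constants in $O(\cdot)$ are absolute, those in $O_\gamma(\cdot)$ may depend on $\gamma$, and $\tilde O$ hides powers of $\ell$. Logarithms are to base 2.

## 2 Preliminaries

We use the randomized version of the model of Woodworth and Srebro (2019).

**Definition 1.** An algorithm *uses $S$ bits* if it keeps only an $S$-bit state between queries. Each query and the output are functions of the state. Each new state is a function of the old state and the oracle's answer. These functions may depend on a read-only random tape, drawn independently of the objective.

Our oracle only needs to return function values.

**Assumption 1.** The function $f$ is convex-concave and twice continuously differentiable. Moreover, $\|\nabla^2f\|\le L$, the Hessian is $\rho$-Lipschitz, $f(0)=0$ and $\|\nabla f(0)\|\le G$.

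**Assumption 2.** The function $f$ is $\mu$-strongly convex in $x$ and $\mu$-strongly concave in $y$. Its saddle point satisfies $\|z^*\|\le R$. We set $\kappa=L/\mu$.

The subproblems that we solve belong to the following class.

**Definition 2.** A twice continuously differentiable function $g$ on $\mathbb R^d$ is *$\ell$-regular* if $2^{-\ell}I\preceq\nabla^2g\preceq2^\ell I$, its Hessian is $2^\ell$-Lipschitz, $|g(0)|\le2^\ell$, and its minimizer has norm at most $2^\ell$.

**Definition 3.** An *evaluator* for $g$ is a deterministic routine. Given a precision $b$ and a point with coordinates in $2^{-b}\mathbb Z\cap[-2^b,2^b]$, it returns the value of $g$ within $2^{-b}$. An evaluator for a matrix returns any requested entry within $2^{-b}$.

A routine that always reads the same part of the tape is deterministic once the tape is fixed. Its output can therefore be recomputed instead of stored.

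## 3 Proximal Point method with limited memory

The PP step from $z_0=(x_0,y_0)$ with stepsize $\eta$ returns the saddle point of
$$h(x,y)=f(x,y)+\frac1{2\eta}\|x-x_0\|^2-\frac1{2\eta}\|y-y_0\|^2.\tag2$$
Our main theorem computes it at a cost that is polylogarithmic in $\eta$.

**Theorem 1.** *Let $\gamma\in(0,1]$ and suppose that Assumption 1 holds. Let $\ell\ge2$ be such that $d$, $L$, $\rho$, $G$, $\eta$, $1/\eta$, $\|z_0\|$ and $1/\epsilon$ are at most $2^\ell$. There is an algorithm that, with probability at least $2/3$, returns a point within distance $\epsilon$ of the saddle point of (2). It uses*
$$O_\gamma\big(d^{1+\gamma}\ell^3\big)\ \text{bits}\qquad\text{and}\qquad O_\gamma(1)\,(d\ell)^{O(\gamma^{-1}\log(2/\gamma))}\ \text{queries}.\tag3$$

Taking one very long step gives the next two results.

**Theorem 2 (Strongly convex-strongly concave case).** *Suppose that Assumptions 1 and 2 hold. With probability at least $2/3$, a point with $\|z-z^*\|\le\epsilon R$ can be found within the bounds (3), where*
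$$\ell=O\big(\log(2+d+\kappa+\rho R/\mu+1/\epsilon)\big).$$

**Theorem 3 (Convex-concave case).** *Suppose that Assumption 1 holds. Let $\mathcal X$ and $\mathcal Y$ be known compact convex sets in the balls of radius $R$ about the origin. With probability at least $2/3$, a point $(\bar x,\bar y)\in\mathcal X\times\mathcal Y$ with*
$$\max_{y\in\mathcal Y}f(\bar x,y)-\min_{x\in\mathcal X}f(x,\bar y)\le\epsilon$$
*can be found within the bounds (3), where $\ell=O(\log(2+d+L+\rho+G+R+1/\epsilon))$.*

For example, suppose that $\kappa=d^{\log d}$ and that $\rho R/\mu$ and $1/\epsilon$ are no larger. The bound for EG and OGDA is then superpolynomial in $d$, while Theorem 2 gives polynomially many queries with $\tilde O(d^{1.01})$ bits. By a packing argument, $\Omega(d\log(1/\epsilon))$ bits are needed just to identify the output. Hence the memory exponent cannot be below 1.

**Remark 1.** The tape can be replaced by a stored seed, as in Newman (1991). The algorithm of Theorem 1 sees only a table of $O_\gamma(\ell)$-bit values at $2^{O_\gamma(d\ell)}$ grid points. Two functions with the same table have solutions within $2\epsilon$ of each other. By Hoeffding's inequality and a union bound over tables, some list of $2^{O_\gamma(d\ell)}$ tapes gives accuracy $3\epsilon$ with probability $3/5$ for every function. An index into this list takes $O_\gamma(d\ell)$ bits.

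## 4 Hessians around one anchor

This section shows how a few stored vectors can encode many directions of a preconditioner. Let $D\ge d$ be an integer larger than a suitable constant $D_0(\gamma)$, and set
$$\delta=D^{-10},\quad\Gamma=D^{15},\quad N=D^{80},\quad m=\lceil D^{\gamma/2}\rceil,\quad s=\frac1{2D\Gamma^2},\quad\lambda=D^{-C_0},$$
where $C_0$ is a large absolute constant. Fix unit vectors $\theta_1,\dots,\theta_N\in\mathbb R^m$ with
$$|\theta_i^\top\theta_j|\le m^{-1/4}\qquad(i\ne j).\tag4$$
Normalized random sign vectors satisfy (4) with positive probability, so such a family exists.

Let $\phi$ be a convex function on $\mathbb R^d$ and let $Z\in\mathbb R^{d\times n}$, with $n\le d$. Draw $U\in\mathbb R^{d\times m}$ and $\zeta\in\mathbb R^n$ with independent standard Gaussian entries. The *anchor* is the proximal point
$$a=\operatorname*{argmin}_{x\in\mathbb R^n}\ \Big\{\frac1N\sum_{i=1}^N\phi(Zx+U\theta_i)+\frac\lambda2\|x\|^2-s\,\zeta^\top x\Big\}.\tag5$$
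The $N$ points $Za+U\theta_i$ are determined by $m+1$ vectors.

**Proposition 1.** *Let $\phi$ be convex, 1-Lipschitz and twice continuously differentiable with bounded Hessian. Suppose that $\phi(0)\le1$, that $\phi(u)\ge\|u\|/\Gamma$ for all $u$, and that the singular values of $Z$ lie in $[1/\Gamma,1]$. Let $H_i=\nabla^2\phi(Za+U\theta_i)$. With probability at least $1-3\delta$,*
$$\sum_{i=1}^N\frac{Z^\top H_iZ}{1+\operatorname{tr}H_i}\succeq\beta I,\qquad\text{where }\beta=D^{-O(1/\gamma)}.$$
*The number $\beta$ does not depend on the bound on the Hessian.*

The normalization is the difficult part. The random linear term in (5) easily makes $\sum_iZ^\top H_iZ$ large. However, this could be due to huge Hessians that are almost parallel, and the normalized sum would then be almost singular.

The proof excludes this in two steps. First, each $H_i$ has at most one dominant direction. Second, perturbing $U$ moves the $N$ points as if they could be perturbed separately, although they all lie in one $m$-dimensional affine subspace.

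## 5 Minimization with a recomputed preconditioner

### 5.1 Describing a sublevel set

Let $g$ be $O(\ell)$-regular. Consider $K=\{g\le c\}$ with $c\le2^{O(\ell)}$, and a point $x$ with $c-g(x)\ge2^{-O(\ell)}$. Define
$$\psi(u)=\|u\|_{K-x}+\|-u\|_{K-x},\qquad\varphi(u)=\big(1+\psi(u)^4\big)^{1/4}.\tag6$$
Thus $\psi$ is a norm and $\varphi$ is a smooth version of it. Suppose that we have an evaluator for a matrix $T$ with
$$\|u\|/\Gamma\le\psi(Tu)\le\|u\|\qquad\text{for all }u.\tag7$$
This evaluator will call the preconditioner of the previous sublevel set. We cannot keep it, because the cost of such calls would multiply from one set to the next. Algorithm 1 replaces it by a description that refers only to $g$.

A *package* consists of a vector $\tilde a\in\mathbb R^d$, a matrix $\tilde U\in\mathbb R^{d\times m}$, a list $\mathcal I$ of indices and positive weights $\omega_i$. It represents the matrix $\sum_{i\in\mathcal I}\omega_i\tilde H_i$, where $\tilde H_i$ is a fixed finite-difference approximation of $\nabla^2\varphi(\tilde a+\tilde U\theta_i)$. A *description* consists of $c$, $x$ and a list of packages. It represents their sum $Q$. Set $\sigma=\beta/(8N)$ and $\tau=\sigma/3$.

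> **Algorithm 1** (Compression)
>
> **Input:** $c$, $x$, an evaluator for $T$, and a solver for regular functions of at most $n$ variables.
>
> Start with $Q=0$ and repeat:
> 1. Draw $t$ uniformly from $[\tau,2\tau]$. Let $P$ project onto the eigenvectors of $T^\top QT$ with eigenvalue below $t$, and let $r$ be its rank. Stop if $r=0$.
> 2. Set $Z=P\Xi/D^2$, where $\Xi$ is a standard Gaussian $d\times\min\{r,n\}$ matrix.
> 3. Draw $U$ and $\zeta$. Use the solver to compute the anchor (5) for $\phi(u)=\varphi(Tu)$.
> 4. Append a package with $\tilde a\approx TZa$, $\tilde U\approx TU$ and $\omega_i\approx(1+\operatorname{tr}H_i)^{-1}$. Choose $\mathcal I$ by the greedy rule of Section 7.5.
> 5. Stop if $r\le n$.

**Proposition 2.** *Suppose that (7) holds and that $5\gamma^{-1}\log D\le\ell\le D$. Suppose also that each call to the solver fails with probability at most $\delta$. With probability $1-O(D^2\delta)$, Algorithm 1 returns a description with*
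$$D^{-O(1/\gamma)}I\preceq T^\top QT\preceq D^5I.\tag8$$
*It makes at most $D^2$ calls to the solver, each on an $O(\ell)$-regular function. Apart from the solver and the evaluators for $g$ and $T$, it uses $O_\gamma(m(d+d^2/n)\ell^3)$ bits. Its own steps, and each evaluation requested by the solver at precision $O_\gamma(\ell)$, take $D^{O(1/\gamma)}$ evaluations of $g$ and $T$. An entry of $Q$ takes $D^{O(1)}$ evaluations of $g$ and none of $T$.*

### 5.2 The algorithm

Call $x$ *$\alpha$-central* in $K$ if $x+\alpha(K-K)\subseteq K$. Algorithm 2 keeps a sublevel set $K$, a central point, and a description of a matrix $Q$ that approximates the shape of $K-K$.

> **Algorithm 2** (Minimization of a regular function)
>
> Initialize $(c,x,Q)$ as in Section 7.6 and repeat:
> 1. Choose $c'\approx(c+g(x))/2$ and let $K'=\{g\le c'\}$.
> 2. Using $Q$ as a preconditioner, sample $D$ nearly uniform points of $K'$. Let $x'$ be their average.
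> 3. If $c'-g(x')$ is below about $2^{-5\ell}$, return $x'$.
> 4. Define $\psi$ by (6) from $(c',x')$. Using $Q$, sample $d$ nearly uniform points of its unit ball. Let $T$ have these points, divided by $2d$, as columns. Recompute a column whenever it is needed.
> 5. Run Algorithm 1 to obtain $Q'$. Replace $(c,x,Q)$ by $(c',x',Q')$.

The solver called in Algorithm 1 is Algorithm 2 in a smaller dimension.

**Theorem 4.** *Let $\gamma\in(0,1]$ and $\ell\ge\max\{2,\log d\}$. Given any evaluator for an $\ell$-regular function on $\mathbb R^d$, Algorithm 2 returns a point within $2^{-\ell}$ of the minimizer with probability at least $2/3$. Its memory and its number of evaluations obey (3). All evaluations have precision $O_\gamma(\ell)$.*

**Remark 2.** The failure probability can be reduced to $3^{-k}$. Run the algorithm $k$ times with $3\ell$ in place of $\ell$, and keep the output with the smallest value at precision $6\ell$. If one run succeeds, smoothness and strong convexity place the selected point within $2^{-\ell}$ of the minimizer.

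## 6 Conclusions

For convex-concave functions with a Lipschitz Hessian, small memory does not force short proximal steps. A step of any length can be computed with $\tilde O(d^{1+\gamma})$ bits and polynomially many queries. Logarithmic dependence on the condition number therefore does not require quadratic memory. Our argument does not cover nonsmooth objectives or general monotone operators, and it does not remove the factor $d^\gamma$.

## 7 Supplementary Material

Theorems 1–3 are deduced from Theorem 4, which is proved independently of them in Sections 7.4–7.6. Each new random choice uses a fresh part of the tape, and each recomputation reuses the same part. Every routine is stopped if it exceeds its stated resources, so the resource bounds also hold when a random step fails.

### 7.1 Proof of Theorem 1

The function $h$ in (2) is strongly convex-strongly concave with modulus $1/\eta$. Let $y(x)=\operatorname{argmax}_yh(x,y)$ and $\Phi(x)=h(x,y(x))$. By the implicit function theorem, $y(\cdot)$ is $\eta L$-Lipschitz and
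$$\nabla^2\Phi(x)=\big(\nabla_{xx}h-\nabla_{xy}h\,(\nabla_{yy}h)^{-1}\nabla_{yx}h\big)(x,y(x)).$$
Hence $\Phi$ is $O(\ell)$-regular.

Theorem 4 evaluates $\Phi$ at precision $b=O_\gamma(\ell)$, so there are $2^{O(db)}$ possible requests. For each requested $x$, the function $-h(x,\cdot)$ is $O(b+\ell)$-regular. We evaluate $\Phi(x)$ by applying Theorem 4 to this function, with $O(db)$ repetitions as in Remark 2. All these inner calls read the same part of the tape.

By a union bound, with probability at least $0.99$ this routine is correct on every possible request. It is then an evaluator for $\Phi$, and it is independent of the rest of the tape.

Apply Theorem 4 and Remark 2 to $\Phi$ to obtain $\hat x$, and then to $-h(\hat x,\cdot)$ to obtain $\hat y$. Since $y(\cdot)$ is $2^{2\ell}$-Lipschitz, accuracy $2^{-O(\ell)}$ in both calls suffices. The memories of the outer and inner calls add and their query counts multiply. This gives (3). ∎

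### 7.2 Proof of Theorem 2

Replace $f(z)$ by $f(Rz)/(\mu R^2)$. The new function has $\mu=R=1$, $L=\kappa$, $G\le\kappa$, and Hessian Lipschitz constant equal to the original $\rho R/\mu$.

The PP step $z_1$ from the origin satisfies $\|z_1-z^*\|^2\le\|z^*\|^2/(1+\eta)$ (Mokhtari et al., 2019, Theorem 2). We may assume $\epsilon\le1$. Apply Theorem 1 with $\eta=4/\epsilon^2$ and accuracy $\epsilon/2$. ∎

### 7.3 Proof of Theorem 3

Let $\pi_{\mathcal X}$ be the convolution of $\frac\Lambda2\operatorname{dist}(\cdot,\mathcal X)^2$ with $\mathcal N(0,\nu^2I)$, and define $\pi_{\mathcal Y}$ in the same way. These functions are convex. Their Hessians are bounded by $\Lambda$ and are $\Lambda/\nu$-Lipschitz. Each exceeds the unsmoothed penalty by between $0$ and $\Lambda\nu^2d/2$. Evaluating them needs no queries.

Let $\hat z$ be the exact PP step from the origin for $f+\pi_{\mathcal X}-\pi_{\mathcal Y}$. Let $\bar z$ be its projection onto $\mathcal X\times\mathcal Y$, and let $\Delta=\|\hat z-\bar z\|$. For $(x,y)\in\mathcal X\times\mathcal Y$, the saddle point inequalities give
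$$f(\hat x,y)-f(x,\hat y)+\frac\Lambda2\Delta^2\le\frac{R^2}\eta+\Lambda\nu^2d.$$
On $\mathcal X\times\mathcal Y$ we have $\|\nabla f\|\le G'=G+2LR$. Convexity and concavity therefore yield
$$f(\bar x,y)-f(x,\bar y)\le2G'\Delta-\frac\Lambda2\Delta^2+\frac{R^2}\eta+\Lambda\nu^2d\le\frac{2G'^2}\Lambda+\frac{R^2}\eta+\Lambda\nu^2d.$$
Choose $\Lambda$, $\eta$ and $1/\nu$ of size $2^{O(\ell)}$ so that this is at most $\epsilon/2$. The gap is $2G'$-Lipschitz on $\mathcal X\times\mathcal Y$ and projection is nonexpansive. It thus suffices to approximate $\hat z$ within $2^{-O(\ell)}$ by Theorem 1, after subtracting a constant from the objective, and to project. ∎

### 7.4 Proof of Proposition 1

Write $w=1/N$ and
$$M=\lambda I+w\sum_iZ^\top H_iZ,\qquad M_i=M-wZ^\top H_iZ.$$
Since $n\le D$, the event $\|\zeta\|>D-1$ has probability at most $e^{-D^2/4}$.

We first show that each Hessian has at most one dominant direction.

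**Lemma 1.** *With probability at least $1-2\delta$, for every $i$ the matrix $wM_i^{-1/2}Z^\top H_iZM_i^{-1/2}$ has at most one eigenvalue above $1/(4n)$.*

*Proof.* Assume $n\ge2$, and fix $U$ and $i$. In this proof, regard $H_i$ and $M_i$ as functions of a variable $x$ in place of $a$. Define
$$p(x)=\lambda x+w\sum_{j\ne i}Z^\top\nabla\phi(Zx+U\theta_j),\qquad e(x)=Z^\top\nabla\phi(Zx+U\theta_i).$$
Then $\|e\|\le1$. Let $\chi_1\ge\dots\ge\chi_n\ge0$ be the eigenvalues of $M_i^{-1/2}Z^\top H_iZM_i^{-1/2}$, and let $\Pi(v)=\prod_l(1+v\chi_l)$.

For every $v\ge0$, the map $p+ve$ is the gradient of a strongly convex function, and hence a diffeomorphism of $\mathbb R^n$. If $\pi$ is the density of $s\zeta$, then
$$x\mapsto\pi\big(p(x)+ve(x)\big)\,\det(M_i)\,\Pi(v)\tag9$$
integrates to 1. For $v=w$ it is the density of $a$.

Let $v_0=s/(2D)\ge w$. On the set $\mathcal G=\{\|p\|\le sD\}$, for $0\le v\le v_0$,
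$$\Big|\ln\frac{\pi(p+ve)}{\pi(p)}\Big|\le\frac{vD}s+\frac{v^2}{2s^2}\le1.$$

Let $\Pi_2(v)=\Pi(v)-1-v\sum_l\chi_l$. This polynomial has nonnegative coefficients and no terms of degree below 2. Hence $\Pi_2(w)\le(w/v_0)^2\Pi(v_0)$. If $w\chi_2>1/(4n)$, then
$$1+w\sum_l\chi_l\le5n\,w\chi_1\le20n^2w^2\chi_1\chi_2\le20n^2\,\Pi_2(w).$$
In that case $\Pi(w)\le21n^2(w/v_0)^2\Pi(v_0)$. Comparing (9) at $v=w$ and at $v=v_0$ gives
$$\Pr\big[a\in\mathcal G,\ w\chi_2>1/(4n)\big]\le160\,n^2(w/v_0)^2.$$
The sum of these bounds over $i$ is $O(D^{66}/N)\le\delta$. Finally, $\|\zeta\|\le D-1$ implies $a\in\mathcal G$ for every $i$. ∎

Next we differentiate the anchor with respect to $U$. For $l\le m$, let $u_l$ be column $l$ of $U$ and set
$$X_l=M^{-1}w\sum_i\theta_{il}Z^\top H_i.$$

**Lemma 2.** *There is $A_0=D^{O(1)}$, with exponent independent of $C_0$, such that with probability at least $1-\delta$,*
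$$\operatorname{tr}M^{-1}\le A_0,\qquad\sum_l\|X_l\|_F^2\le A_0^2,\qquad\sum_{j,l}\big\|H_j^{1/2}(\theta_{jl}I-ZX_l)\big\|_F^2\le A_0^2.$$

*Proof.* Suppose that $\|\zeta\|\le D$. The objective in (5) is then at least $\|x\|/(2\Gamma^2)-\|U\|$, and its value at $0$ is at most $1+\|U\|$. Thus $\|a\|\le2\Gamma^2(1+2\|U\|)$. In all cases $\|a\|\le(1+s\|\zeta\|)/\lambda$. The Gaussian tail bound therefore gives $\mathbb E\|a\|^4\le D^{O(1)}$, with exponent independent of $C_0$ once $D$ is large.

Let $V(\zeta,U)$ be the optimal value in (5). It is concave in $\zeta$ and convex in $U$. By the implicit function theorem it is twice continuously differentiable with bounded Hessian, and
$$\nabla_\zeta V=-sa,\qquad\nabla_{u_l}V=w\sum_i\theta_{il}\nabla\phi(Za+U\theta_i),\qquad\frac{\partial a}{\partial\zeta}=sM^{-1},\qquad\frac{\partial a}{\partial u_l}=-X_l.$$

Gaussian integration by parts gives $s\,\mathbb E\operatorname{tr}M^{-1}=\mathbb E\,\zeta^\top a\le D^{O(1)}$. This controls the first quantity.

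For the third, note that
$$\nabla^2_{u_l}V=w\sum_j\theta_{jl}^2H_j-X_l^\top MX_l=w\sum_j(\theta_{jl}I-ZX_l)^\top H_j(\theta_{jl}I-ZX_l)+\lambda X_l^\top X_l.$$
Integration by parts also gives
$$\mathbb E\sum_l\operatorname{tr}\nabla^2_{u_l}V=\mathbb E\sum_lu_l^\top\nabla_{u_l}V\le w\sum_i\mathbb E\|U\theta_i\|\le\sqrt d.$$
So the third quantity has expectation at most $N\sqrt d$.

For the second, let $\xi_1$ be an entry of $\zeta$ and $\xi_2$ an entry of $U$. Denote the corresponding derivatives by subscripts. Each entry of $sX_l$ is such a mixed derivative $V_{12}$. The identity
$$2(V_{12}^2-V_{11}V_{22})=\partial_2^2(V_1^2)+\partial_1^2(V_2^2)-2\partial_1\partial_2(V_1V_2)$$
holds for smooth functions, and by mollification it holds for $V$ in the sense of distributions. Integrating it against the Gaussian density yields
$$2\,\mathbb E\big[V_{12}^2-V_{11}V_{22}\big]=\mathbb E\big[(\xi_2V_1-\xi_1V_2)^2-V_1^2-V_2^2\big].$$
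We have $V_{11}\le0\le V_{22}$, $|V_1|\le s\|a\|$ and $|V_2|\le1$. Hence $\mathbb EV_{12}^2\le D^{O(1)}$.

Markov's inequality, applied to the three quantities, completes the proof. ∎

From now on, assume the conclusions of Lemmas 1 and 2. Let $\mathcal Z$ be the range of $Z$. The next lemma separates the $N$ points from one another.

**Lemma 3.** *There are $A=D^{O(1/\gamma)}$ and matrices $E_1,\dots,E_N$ with range in $\mathcal Z$ such that, for all $i$ and $j$,*
$$\|E_i\|\le A,\qquad\big\|H_j^{1/2}(E_i-\mathbf 1_{i=j}I)\big\|\le A.$$

*Proof.* Let $Y_i=Z\sum_l\theta_{il}X_l$. Lemma 2 and the Cauchy–Schwarz inequality give
$$\|Y_i\|\le A_0,\qquad\big\|H_j^{1/2}(Y_i-\theta_i^\top\theta_jI)\big\|\le A_0.$$
We may assume $A_0\ge1$. Factoring a difference of $k$-th powers then gives
$$\big\|H_j^{1/2}\big(Y_i^k-(\theta_i^\top\theta_j)^kI\big)\big\|\le kA_0^k.$$

Take $k=\lceil4\log(2N)/\log m\rceil=O(1/\gamma)$, and let $\Theta_{ij}=(\theta_i^\top\theta_j)^k$. The diagonal entries of $\Theta$ equal 1. By (4), the off-diagonal entries of each row have absolute sum at most $1/2$. So $\Theta$ is invertible, and each row of $\Theta^{-1}$ has absolute sum at most 2.

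The matrices $E_i=\sum_{i'}(\Theta^{-1})_{ii'}Y_{i'}^k$ satisfy the claim with $A=2kA_0^k$. ∎

We now prove the proposition. For $u=Zx\in\mathcal Z$, write $q(u)=x^\top Mx$ and $q_i(u)=x^\top M_ix$. Then
$$\frac{\|u\|^2}{A_0}\le q(u)\le\lambda\Gamma^2\|u\|^2+w\sum_j\|H_j^{1/2}u\|^2.\tag{10}$$
Choose $C_0$ so that $\lambda\Gamma^2\le1/(4A_0)$. By Lemma 1, splitting off the top eigenvalue gives linear functionals $h_i$ on $\mathcal Z$ with
$$h_i(u)^2\le w\|H_i^{1/2}u\|^2\le h_i(u)^2+\frac{q_i(u)}{4n}.\tag{11}$$

Call an index $i$ *heavy* if $\|H_i\|\ge\Lambda:=100NA^2$. For heavy $i$, let $v_i$ be a top unit eigenvector of $H_i$ and set $c_i=E_iv_i\in\mathcal Z$. By Lemma 3,
$$\|c_i\|\le A,\qquad\|H_j^{1/2}c_i\|\le A\quad(j\ne i),\qquad\|H_i^{1/2}c_i\|\ge0.9\,\|H_i\|^{1/2}.$$
It follows that $q_i(c_i)\le2A^2\le w\|H_i^{1/2}c_i\|^2$. Therefore $\operatorname{tr}(M^{-1}wZ^\top H_iZ)\ge1/2$. These traces sum to at most $n$, so there are at most $2n$ heavy indices. Also, (11) gives $h_i(c_i)^2\ge w\|H_i\|/2$.

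Suppose that a unit vector $u\in\mathcal Z$ satisfies
$$u^\top H_iu\le\beta_1(1+\operatorname{tr}H_i)\qquad\text{for every }i.\tag{12}$$
For heavy $i$, set $t_i=h_i(u)/h_i(c_i)$. Since $h_i(u)^2\le2d\beta_1w\|H_i\|$, we have $|t_i|\le2\sqrt{d\beta_1}$. Define
$$u'=u-\sum_{i\text{ heavy}}t_ic_i,\qquad\varepsilon_1=4nA\sqrt{d\beta_1}+\sqrt{2d\Lambda\beta_1}.$$
The bounds above have three consequences:

- $\|u'-u\|\le\varepsilon_1$.
- If $i$ is not heavy, then $\|H_i^{1/2}u'\|\le\varepsilon_1$.
- If $i$ is heavy, then $h_i(u-t_ic_i)=0$, so $|h_i(u')|\le\sqrt w\,\varepsilon_1$.

Insert these in the upper bound of (10), using (11) for the at most $2n$ heavy indices. This gives
$$q(u')\le\frac{\|u'\|^2}{4A_0}+\varepsilon_1^2+\frac12q(u').$$
Together with the lower bound of (10), it gives $\|u'\|^2\le4A_0\varepsilon_1^2$. For a small enough $\beta_1=D^{-O(1/\gamma)}$, this contradicts $\|u'\|\ge1-\varepsilon_1$.

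Hence (12) fails for every unit vector of $\mathcal Z$. The proposition follows with $\beta=\beta_1/\Gamma^2$. ∎

### 7.5 Proof of Proposition 2

We need some linear algebra in small space. The following lemma is elementary; faster algorithms for part (a) are given by Liu et al. (2025).

**Lemma 4.** *Let $B$ be a symmetric $d\times d$ matrix given by an evaluator, and let $b\ge\log(2d)$. The entries of the following matrices can be computed to precision $b$ with $O(db)$ bits, using evaluations of $B$ at precision $O(b)$.*

*(a) If $2^{-b}I\preceq B\preceq2^bI$: the inverse of $B$, and a symmetric matrix $W$ such that $WBW$ has eigenvalues between two positive absolute constants. This takes $\mathrm{poly}(d,b)$ evaluations.*

*(b) If $0\preceq B\preceq\Lambda I$, no eigenvalue is within $\nu$ of $t$, and $\Lambda,1/\nu\le2^b$: the projector onto the eigenvectors with eigenvalue below $t$. This takes $\mathrm{poly}(d,b,\Lambda/\nu)$ evaluations.*

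*Proof.* (a) Round and scale $B$ to an integer matrix with $O(b)$-bit entries. By Cramer's rule it suffices to compute determinants, which are $O(db)$-bit integers.

Modulo a prime larger than $d$, compute the traces of the first $d$ powers by repeated matrix-vector products. Newton's identities then give the determinant modulo that prime. This stores $O(d)$ residues. Combine the results for successive primes by Chinese remaindering.

For $W$, take $\sum_j2^j(B+4^jI)^{-1}$ over a fixed range of integers $j$ such that the numbers $4^j$ cover the range of the spectrum. For an eigenvalue $\chi$, the sum $\sum_j2^j/(\chi+4^j)$ is within constant factors of $\chi^{-1/2}$.

(b) Take the Bernstein polynomial of degree $O(b\Lambda^2/\nu^2)$ for the step function on $[0,\Lambda]$. Its values lie in $[0,1]$. By Hoeffding's inequality it is accurate to $2^{-b-1}$ on the spectrum. Its Chebyshev coefficients are at most 2 in absolute value. Apply it to a coordinate vector by the three-term Chebyshev recurrence. This stores $O(1)$ vectors and amplifies rounding errors by a polynomial in the degree. ∎

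**Smoothness of $\varphi$.** The set $K-x$ lies between balls of radii $2^{-O(\ell)}$ and $2^{O(\ell)}$ about the origin. For $u\ne0$, let $z=x+u/\|u\|_{K-x}$ be the corresponding boundary point. The gradient of the gauge at $u$ is
$$\frac{\nabla g(z)}{\nabla g(z)^\top(z-x)}.$$
By convexity, the denominator is at least $c-g(x)\ge2^{-O(\ell)}$. So $\psi$ is twice continuously differentiable away from the origin. Near the unit sphere, its Hessian is bounded and Lipschitz with constants $2^{O(\ell)}$.

By homogeneity, $\nabla^2\varphi$ is bounded and Lipschitz on all of $\mathbb R^d$, again with constants $2^{O(\ell)}$. The function $\varphi$ is the 4-norm of the pair $(1,\psi)$. It is therefore convex, at least $\psi$, and 1-Lipschitz with respect to $\psi$. By (7), $\phi=\varphi(T\,\cdot)$ satisfies the hypotheses of Proposition 1.

Since $\|T\|\le2^{O(\ell)}$, the objective in (5) is $O(\ell)$-regular when $\|U\|,\|\zeta\|\le D^2$. This event fails with probability less than $\delta$.

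Bisection along a ray evaluates $\varphi$ to precision $b$ from $O(b+\ell)$ evaluations of $g$ at precision $O(b+\ell)$. Finite differences then give $\nabla^2\varphi$ to accuracy $2^{-C\ell}$, for any constant $C$. We symmetrize the result and add a tiny multiple of the identity, so that $\tilde H_i\succeq0$.

**One package.** With probability $1-O(\delta)$, no eigenvalue of $T^\top QT$ lies within $\tau\delta/d$ of $t$. Lemma 4(b) then gives an evaluator for $P$, and $r=\operatorname{tr}P$.

In an orthonormal basis of the range of $P$, the matrix $P\Xi$ is standard Gaussian with at least as many rows as columns. Each column is within $\delta/d$ of the span of the others with probability at most $\delta/d$. Hence the singular values of $Z$ lie in $[1/\Gamma,1]$ with probability $1-O(\delta)$. So Proposition 1 applies.

Compute $a$, $\tilde a$, $\tilde U$ and the weights to accuracy $2^{-C\ell}$, for a large constant $C$. Recall that $\nabla^2\varphi$ is Lipschitz and that $\log(N/\beta)=O(\ell)$. The matrices $B_i=\omega_iZ^\top T^\top\tilde H_iTZ$ therefore satisfy
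$$\sum_{i=1}^NB_i\succeq\frac\beta2I,\qquad\operatorname{tr}B_i\le\operatorname{tr}\big(\omega_iT^\top\tilde H_iT\big)\le2.$$

The greedy rule starts from the empty list. Let $S=\sigma I+\sum_{i\in\mathcal I}B_i$. Estimate each $\operatorname{tr}(S^{-1}B_i)$ within $1/2$ by Lemma 4(a). While some estimate exceeds $3/2$, append that index.

Each addition at least doubles $\det S$. Thus $2^{|\mathcal I|}\le(1+2|\mathcal I|/\sigma)^{\min\{r,n\}}$, which gives $|\mathcal I|=O(\gamma^{-1}\min\{r,n\}\log D)$. At the end $B_i\preceq2S$ for all $i$, so $S\succeq\beta I/(4N)=2\sigma I$.

Let $Q_+$ be the matrix of the new package. Since $\|Z\|\le1$, we obtain
$$u^\top T^\top Q_+Tu\ge\sigma\|u\|^2\qquad\text{for all }u\text{ in the range of }Z.\tag{13}$$

**Number of packages.** Write $\bar Q=T^\top QT$ and $\bar Q_+=T^\top Q_+T$. On the range of $Z$, the quadratic form of $\bar Q+\tau I$ is at most $3\tau\|u\|^2=\sigma\|u\|^2$. By (13) and the min-max principle, a round with $r>n$ multiplies $\det(\bar Q+\tau I)$ by at least $2^n$.

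Each package adds at most $D^2$ to $\operatorname{tr}\bar Q$. Hence the number of rounds is at most
$$1+O\big(\gamma^{-1}(d/n)\log D\big)\le D^2.$$
This also proves the upper bound in (8).

If the algorithm stops with $r=0$, then $\bar Q\succeq\tau I$. Otherwise, in the last round the ranges of $Z$ and $P$ coincide. For any $u$, with $\bar Q$ taken before that round,
$$\|\bar Q^{1/2}u\|\ge\sqrt\tau\,\|(I-P)u\|,\qquad\|\bar Q_+^{1/2}u\|\ge\sqrt\sigma\,\|Pu\|-D\,\|(I-P)u\|.$$
These two inequalities give the lower bound in (8) for $\bar Q+\bar Q_+$.

**Resources.** A package holds $(m+1)d+2|\mathcal I|$ numbers of $O(\ell)$ bits each. Multiplying by the number of rounds gives the memory bound. An entry of $Q$ is a sum of at most $D^4$ finite differences of $\varphi$, and does not involve $T$.

The matrices $\bar Q$, $P$, $Z$, $B_i$ and $S^{-1}$ are never stored. Their evaluators, and the evaluator for (5), are compositions of a bounded number of matrix products, sums and applications of Lemma 4. Each layer of such a composition uses $O_\gamma(d\ell)$ bits and makes $D^{O(1/\gamma)}$ calls to the layer below. This gives the stated costs. ∎

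### 7.6 Proof of Theorem 4

We use the following classical sampling result (Applegate and Kannan, 1991; see also Frieze et al., 1994).

**Lemma 5.** *Let a convex body $K\subset\mathbb R^d$ contain the unit ball and lie in the ball of radius $R$. Given an evaluator for its gauge and $\nu\in(0,1/2)$, one can generate a point that, under a suitable coupling, is within $\nu$ of a uniform point of $K$ with probability at least $1-\nu$. This takes $\mathrm{poly}(d,R,1/\nu)$ evaluations and $O(d\log(dR/\nu))$ bits.*

The cited result is the polynomial mixing of the Metropolis grid walk on a cube, for a log-concave density with Lipschitz logarithm. It is applied to the density proportional to $\exp(-\Lambda(\|u\|_K-1)_+)$, with $\Lambda$ a large multiple of $d/\nu$. The walk stores only its position and a counter. Its acceptance probabilities are needed only to inverse polynomial accuracy. We always take $\nu=D^{-20}$.

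We first analyze one level of the recursion. Assume that $5\gamma^{-1}\log D\le\ell\le D$, and that each call to the lower solver fails with probability at most $\delta$.

**Initialization.** Let $\vartheta$ vanish on $(-\infty,0]$ and satisfy $\vartheta''(t)=\min\{t_+,1\}$. Add $2^\ell\vartheta(\|x\|-2^\ell)$ to $g$. This keeps the minimizer $x^*$, and the new function is $O(\ell)$-regular.

For $c=2^{3\ell+2}$, the set $K=\{g\le c\}$ lies between the balls of radii $2^\ell$ and $5\cdot2^\ell$ about the origin. Start with this $c$, with $x=0$ and with $Q=4^{-\ell}I$.

**Invariant.** Let $\alpha=D^{-4}$. At the start of each iteration, $x$ is $\alpha$-central in $K$, $c-g(x)\ge2^{-5\ell-1}$, and
$$D^{-C_1/\gamma}\|u\|_{K-K}\le(u^\top Qu)^{1/2}\le D^{C_1/\gamma}\|u\|_{K-K}\qquad\text{for all }u.\tag{14}$$
Here $C_1$ is an absolute constant. The invariant holds initially, and we now show that an iteration preserves it.

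*The new center.* Choose $c'$ in the middle half of the interval $[g(x),c]$. By convexity,
$$x+\tfrac14(K-x)\subseteq K'\subseteq K.$$
Let $W$ be the matrix of Lemma 4(a) for $Q$. By (14), in the coordinates given by a suitable multiple of $W$, the body $K'-x$ satisfies Lemma 5 with $R=D^{O(1/\gamma)}$.

The centroid $z$ of $K'$ is $1/(d+1)$-central, by the classical inclusion $z-K'\subseteq d(K'-z)$. With probability $(1-\frac1{2d})^d\ge\frac12$, a uniform point of $K'$ lies in $(1-\frac1{2d})K'+\frac1{2d}z$. Such a point is $1/(4d^2)$-central.

The average of $D$ independent uniform points is therefore $1/(4d^2D)$-central, except with probability $2^{-D}$. Allowing for the sampling error, $x'$ is $\alpha$-central in $K'$ with probability at least $1-\delta$.

In Step 3 we compare $2^{-5\ell}$ with an estimate of $c'-g(x')$ that is accurate to $2^{-5\ell-1}$. If the algorithm continues, then $c'-g(x')\ge2^{-5\ell-1}$.

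*The matrix $T$.* Centrality gives
$$2\|u\|_{K'-K'}\le\psi(u)\le\frac2\alpha\|u\|_{K'-K'}.\tag{15}$$
So Lemma 5 also applies to the unit ball of $\psi$, in the coordinates given by a multiple of $W$.

Let $y_1,\dots,y_d$ be independent uniform points of this ball. Take a linear functional whose maximum on the ball is 1. By the Brunn–Minkowski inequality and symmetry, its value at $y_j$ has density at most $d/2$. Hence the $\psi$-distance from $y_j$ to the span of the other points is below $\delta/d^2$ with probability at most $\delta/d$.

Outside these events,
$$\frac\delta{d^2}\|u\|_\infty\le\psi\Big(\sum_ju_jy_j\Big)\le\|u\|_1\qquad\text{for all }u.$$
Dividing by $2d$ and allowing for the sampling error gives (7), with probability at least $1-2\delta$. Rerunning the walks on the same part of the tape, at the same precision, gives an evaluator for $T$. It costs $D^{O(1/\gamma)}$ evaluations of $g$.

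*The new description.* Proposition 2, together with (7) and (15), gives (14) for $K'$ and $Q'$. The constants in (7), (8) and (15) do not depend on $C_1$, which affects only the cost of sampling. So $C_1$ can be fixed once, and the quality of the preconditioner does not deteriorate.

The new description does not refer to $Q$ or $T$, and both are discarded. So the cost of an iteration does not grow either.

**Termination.** Centrality gives $x+\alpha(x-x^*)\in K$. By convexity,
$$c-g(x)\ge\frac\alpha2\big(c-g(x^*)\big).\tag{16}$$
Each iteration therefore multiplies $c-g(x^*)$ by at most $1-\alpha/8$. The algorithm stops after $O(\ell/\alpha)\le D^6$ iterations.

At that time, (16) for $(c',x')$ gives $g(x')-g(x^*)\le4\alpha^{-1}2^{-5\ell}\le2^{-4\ell}$. Strong convexity then gives $\|x'-x^*\|\le2^{-\ell}$. The total failure probability is $O(D^8\delta)<1/3$.

**Recursion.** Let $d$ now denote the original dimension, and set
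$$J=\lceil\log(4/\gamma)\rceil,\qquad\Omega=d^{1+\gamma/2},\qquad n_j=\big\lfloor\Omega^{\,1-2^{-j}}\big\rfloor\quad(0\le j\le J).$$
Then $n_0=1$, $n_J\ge d$ and $n_j^2/n_{j-1}\le2\Omega$.

Level 0 minimizes a function of one variable by bisection on a finite-difference derivative. Level $j\ge1$ runs Algorithm 2 in dimension at most $n_j$, with $n=n_{j-1}$. Its solver is level $j-1$, repeated $O(\log D)$ times as in Remark 2. The evaluator passed to the solver is independent of the solver's own part of the tape. The analysis above therefore applies at each level by induction.

The regularity parameter and the precision grow by a constant factor per level. Take $D$ to be a sufficiently large multiple of $d+\ell$, depending on $\gamma$. Increase the initial $\ell$ by $5\gamma^{-1}\log D=O_\gamma(\ell)$. Then $5\gamma^{-1}\log D\le\ell\le D$ holds at every level, and every precision is $O_\gamma(\ell)$.

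At any time, one call per level is active. It holds two descriptions and the workspace of a bounded number of evaluators. By Proposition 2, the total memory is
$$O_\gamma\big(m\,\Omega\,\ell^{3}\big).$$
To obtain the exact form in (3), note that the vectors in the packages take only $O_\gamma(m\Omega\ell^2)$ bits, while the indices, weights and workspace take $O_\gamma(\Omega\ell^3)$ bits. Since $m=O_\gamma(d^{\gamma/2}\ell)$, the total is $O_\gamma(d^{1+\gamma}\ell^3)$.

Finally, each level multiplies the number of evaluations by $D^{O(1/\gamma)}$. The total is $D^{O(J/\gamma)}$, which is the query bound in (3). ∎
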